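\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=13.5cm,textheight=21cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\n}[1]{\mathcal{#1}}
\newcommand{\s}[1]{\mathscr{#1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\ex}{ex}

\title{Ramification at $p$ of torsion modular forms of weight one}
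\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Galois representation of a non-Eisenstein Katz eigenform of weight one and level $Np^n$, with coefficients modulo $p^k$, is trivial on the upper ramification groups at $p$ of index greater than $2n+65$. The bound is independent of $k$, $N$ and $p$. We also show that every modular Galois representation modulo $p^k$ with absolutely irreducible residual representation occurs in weight one at some level $Np^n$. The proofs use the perfectoid modular curve and a torsion form of Sen theory.
\end{abstract}

\section*{Introduction}

Let $p$ be any prime, let $C$ be the completion of $\overline{\bb{Q}}_p$, and normalize its valuation by $\val(p)=1$. We view $G=\Gal(\overline{\bb{Q}}_p/\Qp)$ as a subgroup of $G_{\bb{Q}}$, and we write $G^u$ for its ramification groups in the upper numbering. The \emph{depth} $\dep(V)$ of a representation $V$ of $G$, or of a Galois extension of $\Qp$, is the least $v\geq 0$ such that $G^u$ acts trivially for all $u>v$. Unadorned tensor products are taken over $\Zp$.

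Let $N\geq 3$ be prime to $p$. The Galois representation of a classical eigenform of weight one has finite image \cite{DS}. If the level is $\Gamma(Np^n)$, it is unramified at $p$ for $n=0$, and has depth at most $n-1$ otherwise. Katz forms of weight one modulo $p^k$ need not lift to characteristic zero, and one would like to know what remains of this statement for them.

For $n=0$ the representation is still unramified at $p$. This is due to Gross, Edixhoven, Coleman--Voloch and Wiese modulo $p$ \cite{Gr,Ed,CV,Wi}, and to Calegari--Geraghty and Calegari--Specter modulo $p^k$ \cite{CG,CS}; see \cite{ERX,DDW} for Hilbert modular forms. It is the local input in the integral $R=\bb{T}$ theorems of \cite{CG,Cal}, and Calegari notes that unramifiedness at $p$ seems essential to the method. The proofs compare two ordinary forms of higher weight attached to the given form, and these need not exist when $p$ divides the level. For $n>0$, congruences with higher weight bound the depth by a linear function of $n$ and $k$, as they do in any weight. To our knowledge no bound independent of $k$ was known. The purpose of this paper is to prove one.

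Let $K_n=\Qp(\mu_{Np^n})$, with ring of integers $\n{O}_n$. Let $X_n/\n{O}_n$ be the Katz--Mazur modular curve of level $\Gamma(Np^n)$, let $\omega$ be its Hodge bundle, and put
\[
\n{M}_n=\HH^0(X_n,\omega\otimes\Qp/\Zp).
\]
Let $\m$ be a non-Eisenstein maximal ideal of the Hecke algebra, and let $T$ be the component at $\m$ of the $p$-adic Hecke algebra of tame level $\Gamma(N)$. The ring $T$ acts on $\n{M}_{n,\m}$ and carries a representation $\rho:G_{\bb{Q}}\to\GL_2(T)$. We denote by $I_u\subset T$ the ideal generated by the entries of $\rho(g)-1$ for $g\in G^u$.

\begin{theo}\label{TheoA}
Let $0\leq j\leq n$. Then $p^jI_u$ annihilates $\n{M}_{n,\m}$ for $u>2n-j+65$. In particular, the Galois representation with values in the Hecke algebra of $\n{M}_{n,\m}$ has depth at most $2n+65$.
\end{theo}

In terms of eigenforms, including those for $\Gamma_1(Np^n)$, this reads as follows.

\begin{cor}\label{CorA}
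Let $A$ be a local $\n{O}_n$-algebra of finite cardinality. Let $f\in\HH^0(X_n,\omega\otimes_{\n{O}_n}A)$ be a non-Eisenstein eigenform whose annihilator in $A$ is zero. Then $\rho_f:G_{\bb{Q}}\to\GL_2(A)$ has depth at most $2n+65$.

Consequently, let $r:G\to\GL_2(\n{O}_E)$ be continuous, with $E/\Qp$ finite. Suppose that every $r\bmod p^k$ is, after extension of scalars, of the form $\rho_f|_G$, with $n$ fixed and $N$ allowed to depend on $k$. Then $r$ is potentially unramified.
\end{cor}

The second assertion concerns the kind of limit which appears in Taylor--Wiles patching. The constant $65$ has not been optimized. For $j=n$ the theorem is sharp up to this constant (Remark \ref{RemSharp}). We do not know whether the coefficient $2$ is optimal for $j=0$, and we do not determine the exact local deformation ring at a given level.

Our second result shows that no condition at all survives when $n$ is allowed to grow.

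\begin{theo}\label{TheoB}
The ring $T$ acts faithfully on $\bigcup_n\n{M}_{n,\m}$. Every finite quotient of $T$ by an open ideal is a quotient of the Hecke algebra of $\n{M}_{n,\m}$ for $n$ large enough.
\end{theo}

This applies, for example, when no Artin representation lifts $\rho\bmod\m$. The proof relies on the vanishing of $\HH^1(\omega)$ at infinite level, due to Rodr\'iguez Camargo \cite{RC}.

The proof of Theorem \ref{TheoA} has three steps.
\begin{itemize}
\item To a torsion form $f$ of weight one we attach a Galois invariant class in \'etale cohomology with $\n{O}_C$-coefficients. The Fourier coefficients of $f$ are recovered from it by Galois equivariant functionals, up to a fixed power of $p$.
\item In rank two, an invariant vector and an invariant functional force the Sen operator to annihilate their pairing.
\item A torsion representation whose Sen operator vanishes has depth bounded in terms of its reduction modulo $p$.
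\end{itemize}
The closest earlier work is that of Pan \cite{Pan}, who describes the Sen operator on the weight one part of rational completed cohomology in terms of classical and overconvergent forms. Our first step is an integral counterpart of a piece of that description. Explicit cocycles on the flag variety are used in \cite{Pan} and by Howe \cite{Ho}, and the use of Hodge--Tate sections as Hasse invariants is due to Scholze \cite{Sch15}. The last step is a quantitative version of arguments of Sen \cite{Sen72,Sen73}.

The paper is organized as follows. Section \ref{SecCurves} collects the facts on modular curves that we need. In Section \ref{SecDepth} we study how the depth of a torsion module varies along its $p$-adic filtration. Section \ref{SecSen} contains the second and third steps, which are purely local. The cohomology classes are constructed in Section \ref{SecClasses}, and the main theorems are proved in Section \ref{SecProofs}.

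\section{Recollections on modular curves}\label{SecCurves}

\subsection*{Integral models}

For each primitive $Np^n$-th root of unity $\zeta\in\n{O}_n$, consider the compactified moduli space over $\n{O}_n$ of elliptic curves with a Drinfeld basis of the $Np^n$-torsion of Weil pairing $\zeta$. The scheme $X_n$ is the disjoint union of these curves. Its generic fiber is the base change of the usual curve $X(Np^n)/\bb{Q}$.

By \cite{KM}, $X_n$ is regular and the maps $X_{n+1}\to X_n$ are faithfully flat. The group $\GL_2(\bb{Z}/Np^n)$ is transitive on the cusps, and every component of the special fiber meets a cusp. Let $a_r(f)$, for $r\in\frac{1}{Np^n}\bb{Z}_{\geq0}$, denote the Fourier coefficients of a form $f$ at the Tate curve with bases $(\zeta_N,q^{1/N})$ and $(\zeta_{p^n},q^{1/p^n})$. The \emph{$q$-expansion principle} says that $f$ vanishes if $a_r(gf)=0$ for all $r$ and all $g\in\GL_2(\bb{Z}/Np^n)$.

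Let $\n{X}\sim\varprojlim_nX(Np^n)_C$ be the perfectoid modular curve \cite{Sch15}. It is the product of a profinite set and of one geometric component, and it has commuting actions of $\GL_2(\Zp)$ and $G$. We write $\omega^+\subset\omega$ for the lattice coming from $X_0$. The following is \cite[Prop.~4.2, Theo.~4.1, Cor.~4.2 and 4.3]{RC}, applied to each component.

\begin{prop}\label{PropVan}
We have $\HH^1(X_n,\omega^j)=0$ for $j\geq2$, and $\HH^1(\n{X},\omega)=0$. Moreover
\[
\HH^0(\n{X},\omega^j)=\Big(\varprojlim_k\varinjlim_n\HH^0(X_n,\omega^j/p^k)\otimes_{\n{O}_n}\n{O}_C\Big)[1/p].
\]
\end{prop}

\subsection*{Hecke operators}

Let $\bb{T}=\Zp[t_\ell,s_\ell^{\pm1}:\ell\nmid Np]$. The operator $t_\ell$ is the sum of the pullbacks along $(E,\alpha)\mapsto(E',\varphi\circ\alpha)$, where $\varphi:E\to E'$ runs over the isogenies of degree $\ell$. The operator $s_\ell$ is the pullback attached to $\varphi=[\ell]$. Here $\varphi$ acts on $\omega$ by $(\deg\varphi)^{-1}\varphi^*$, and on $\omega^j$ by the $j$-th power of this map. In weight one, $t_\ell$ is the classical $T_\ell$ and $\ell s_\ell$ is the diamond operator. On \'etale cohomology, the geometric Frobenius at $\ell$ is a root of
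\begin{equation}\label{eqES}
X^2-t_\ell X+\ell s_\ell .
\end{equation}

We fix a maximal ideal $\m\subset\bb{T}$ with finite residue field which is \emph{non-Eisenstein}. This means that the polynomials (\ref{eqES}) modulo $\m$ are the characteristic polynomials of an absolutely irreducible representation of $G_{\bb{Q}}$. Localization at $\m$ kills $\HH^0_{et}$ of the modular curves, and also the \'etale and coherent cohomology of the cusps. In particular, all forms in the localized spaces are cuspidal.

Put $\Gamma_n=1+p^n\Mat_2(\Zp)$ for $n\geq1$, and
\[
\n{H}=\varinjlim_n\HH^1_{et}(X(Np^n)_{\overline{\bb{Q}}},\Qp/\Zp).
\]
Let $\Lambda$ be a flat $\Zp$-module with an action of $\Gamma_n$ which is smooth on each $\Lambda/p^k$. The Hochschild--Serre spectral sequence for the open curves gives
\begin{equation}\label{eqHS}
(\n{H}_\m\otimes\Lambda)^{\Gamma_n}=\HH^1_{et}(Y(Np^n)_{\overline{\bb{Q}}},\Lambda\otimes\Qp/\Zp)_\m .
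\end{equation}
This group is divisible, because $Y(Np^n)$ is an affine curve.

The ring $T$ of the introduction is the inverse limit of the images of $\bb{T}$ in the endomorphism rings of the finite groups $\n{H}_\m^{\Gamma_n}[p^k]$. By \cite{Ca94,BLR} there is a continuous $\rho:G_{\bb{Q}}\to\GL_2(T)$ with characteristic polynomials (\ref{eqES}), and $T[G_{\bb{Q}}]$ acts on $\n{H}_\m$ through the surjection $T[G_{\bb{Q}}]\to\Mat_2(T)$. Thus $G^u$ acts trivially on a $T[G_{\bb{Q}}]$-submodule of $\n{H}_\m\otimes\Lambda$ if and only if $I_u$ annihilates it.

\subsection*{The Hodge--Tate sections}

The Hodge--Tate map attaches to $\xi\in\Zp^2$ a section $e(\xi)\in\HH^0(\n{X},\omega^+)$, linear in $\xi$ and fixed by $G$, with $g\cdot e(\xi)=e(g\xi)$. We write $e_i=e(\varepsilon_i)$, where $\varepsilon_1,\varepsilon_2$ is the standard basis, and $x=e_1/e_2$. We use the following facts, see \cite[\S III.3, IV.1]{Sch15} and \cite[\S1]{PS}.
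\begin{enumerate}
\item[i.] The section $e(\xi)$ is \emph{Hecke invariant}: it is preserved by the action of isogenies fixed above. Multiplication by it therefore commutes with $\bb{T}$.
\item[ii.] Its reduction modulo $p^n$ comes from $\HH^0(X_n,\omega/p^n)$.
\item[iii.] The $q$-expansions of $e_1$ and $e_2$ are $0$ and $1$, for a suitable sign of the Weil pairing.
\item[iv.] At every point $\max(|e_1|,|e_2|)\geq|p|^2$. This is Fargues' bound \cite{Fa}, in a form valid also for $p=2$.
\item[v.] The opens $\n{U}=\{|x|\leq1\}$, $\n{V}=\{|x|\geq1\}$ and $\n{Z}=\n{U}\cap\n{V}$ are affinoid perfectoid. They come from finite level, and the functions of finite level are dense.
\end{enumerate}
These three opens are stable under $\Gamma_1$, under $G$, and under the Hecke correspondences.

\section{The depth of a torsion Galois module}\label{SecDepth}

\subsection*{Abelian extensions}

Let $L/\Qp$ be finite Galois, and let $v\geq\dep(L)$. Let $\phi$ be a continuous homomorphism from $G_L$ to a finite abelian $p$-group. We define its \emph{excess} $\ex(\phi)$ to be the least $t\geq0$ such that $\phi(G^u)=0$ for all $u>v+t$.

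We will use Ax's theorem \cite{Ax} in the following form: if $z\in\overline{\bb{Q}}_p$ satisfies $\val(gz-z)\geq0$ for all $g\in G_L$, then $\val(z-z')\geq-2$ for some $z'\in L$. It holds for any finite extension $L$ of $\Qp$.

\begin{lem}\label{LemChar}
The following holds.
\begin{enumerate}
\item $\ex(\phi)\leq\max(\ex(p\phi),1)+1$.
\item $\ex(\phi)\geq\ex(p\phi)+\min(\ex(p\phi),1)$.
\item If $\phi$ has values in $\Qp/\Zp$ and is a coboundary in $C/\n{O}_C$, then $\ex(\phi)\leq4$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e$ be the ramification index of $L$, and let $U^i\subset L^\times$ be the higher unit groups. View $\phi$ as a map on $L^\times$. Let $w(\phi)$ be the largest $i\geq1$ with $\phi(U^i)\neq0$, or $0$ if there is none. For $u>v$ we have $G^u=G_L^{\psi(u)}$, and the Herbrand function of $L/\Qp$ satisfies $\psi(u)=\psi(v)+e(u-v)$. By local class field theory \cite[Ch.~IV, XV]{Se},
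\[
e\cdot\ex(\phi)=\max(0,w(\phi)-\psi(v)),\qquad\text{where }\psi(v)\geq0 .
\]
Since $U^{i+e}=(U^i)^p$ for $i>e$, we have $w(\phi)\leq\max(w(p\phi),e)+e$. Since $(U^i)^p\subset U^{\min(pi,i+e)}$, we have $w(\phi)\geq w(p\phi)+\min(w(p\phi),e)$. This gives (1) and (2).

For (3), write $\phi(g)\equiv gz-z$ modulo $\n{O}_C$, with $z$ algebraic. Let $L'/L$ be the cyclic extension cut out by $\phi$, of degree $p^r$, and let $\sigma$ be the generator with $\phi(\sigma)=p^{-r}$. By Ax's theorem there is $z'\in L'$ with $\val(z-z')\geq-2$. The element $y=p^{-r}-(\sigma z'-z')$ has $\val(y)\geq-2$ and $\Tr_{L'/L}(y)=1$. Hence the different $\mathfrak{d}$ of $L'/L$ satisfies $e\val(\mathfrak{d})<2e+1$. On the other hand, if $w(\phi)\geq1$ then
\[
e\val(\mathfrak{d})=\int_{-1}^\infty\big(1-|\Gal(L'/L)^w|^{-1}\big)\,dw\geq\frac{w(\phi)+1}{2}.
\]
Therefore $w(\phi)\leq4e$.
\end{proof}

\subsection*{The $p$-adic filtration}

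In this subsection $V$ is a $\Zp[G]$-module killed by a power of $p$, on which an open subgroup of $G$ acts trivially.

\begin{prop}\label{PropFil}
We have $\dep(V[p^3])\leq\dep(V[p])+4$. Let $v\geq\dep(V[p^3])$, and put $\delta_j=\max(v,\dep(p^jV))$. Then:
\begin{enumerate}
\item $\delta_0\leq\delta_j+j+1$ for all $j\geq0$;
\item if $\delta_0\leq\delta_5+4$, then $\delta_0\leq v+7$.
\end{enumerate}
In particular, if $p^kV=0$ then $\dep(V)\leq\dep(V[p])+k+5$.
\end{prop}

\begin{proof}
Let $i\geq1$. On the subgroup acting trivially on $V[p^i]$, the map $g\mapsto g-1$ is a homomorphism to $\Hom(V[p^{i+1}],V[p])$. It is killed by $p$, so it has excess at most $2$ by Lemma \ref{LemChar}(1). This gives the first assertion.

Put $d_j=\delta_j-\delta_{j+1}\geq0$. Let $L$ be the field cut out by $V[p^3]$ and $p^{j+3}V$; its depth is at most $\delta_{j+3}$. The map $\phi(g)=p^j(g-1)$ is a homomorphism from $G_L$ to $\Hom(V,V[p^3])$. Relative to $\delta_{j+3}$ we have $\ex(\phi)=d_j+d_{j+1}+d_{j+2}$ and $\ex(p\phi)=d_{j+1}+d_{j+2}$. Lemma \ref{LemChar} gives
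\begin{equation}\label{eqIncr}
\min(1,d_{j+1}+d_{j+2})\leq d_j\leq\max(1,2-d_{j+1}-d_{j+2}).
\end{equation}

Suppose that $d_j<1$. By induction, the first inequality gives $d_i<1$ and $d_i\geq d_{i+1}+d_{i+2}$ for all $i\geq j$. Summing over $i\geq j$ we find
\begin{equation}\label{eqTail}
\sum_{i\geq j}d_i\leq2d_j+d_{j+1}<3 .
\end{equation}
If $d_j>1$, the second inequality of (\ref{eqIncr}) gives $d_j\leq2$ and $d_{j+1}<1$. So at most one $d_j$ exceeds $1$, and (1) follows. Under the hypothesis of (2) there is $j\leq4$ with $d_j<1$. Then $\sum_{i<j}d_i\leq4$, and (2) follows from (\ref{eqTail}).
\end{proof}

\subsection*{Modular Jacobians}

\begin{prop}\label{PropJac}
For $n\geq1$, the module $\HH^1_{et}(X(Np^n)_{\overline{\bb{Q}}},\bb{Z}/p)$ has depth at most $n+3$.
\end{prop}

\begin{proof}
This module is dual to $J[p]$, where $J=\mathrm{Pic}^0(X(Np^n))$ is an abelian variety over $\bb{Q}$. Let $\ell\neq p$ be an odd prime. The automorphic representations which contribute to the $\ell$-adic Tate module of $J$ have a $\Gamma_n$-fixed vector, hence depth at most $n-1$ at $p$. The local Langlands correspondence preserves depth \cite{BH}. By local-global compatibility \cite{Ca86}, the field $L=\Qp(J[\ell])$ therefore has depth at most $n-1$.

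The variety $J$ is semistable over $L$. So $J[p]$ has a $G$-stable submodule which is finite flat over $\n{O}_L$, and whose quotient is unramified over $L$ \cite{SGA}. By Fontaine's theorem \cite[Th.~A]{Fo}, $G_L^w$ acts trivially on this submodule for $w>2e(L/\Qp)$. Hence the submodule and the quotient have depth at most $n+1$. Over the field which they cut out, the action on $J[p]$ is given by a homomorphism killed by $p$. We conclude by Lemma \ref{LemChar}(1).
\end{proof}

\section{Sen theory in rank two with torsion coefficients}\label{SecSen}

Let $B$ be a commutative, $p$-torsion free and $p$-adically complete $\Zp$-algebra. Let $\rho:G\to\GL_2(B)$ be continuous for the $p$-adic topology. Let $K/\Qp$ be a finite Galois extension, with different $\mathfrak{d}_K$, such that $\det\rho$ is trivial on $G_K$. Let $v$ be an integer which bounds the depths of $K$ and of $\rho\bmod p$.

Let $W$ be a $\Mat_2(B)$-module in which every element is killed by a power of $p$. The group $G$ acts on $W$ through $\rho$, and diagonally on $W\otimes\n{O}_C$. We write ${}^g(\cdot)$ for the action of $g$ on the factor $\n{O}_C$ alone.

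\begin{theo}\label{TheoSen}
Let $\alpha\in W\otimes\n{O}_C$ be fixed by $G_K$. Let $b:W\otimes\n{O}_C\to C/\n{O}_C$ be $\n{O}_C$-linear and $G_K$-equivariant. Let $u>v+21$, and let $t$ belong to the ideal of $B$ generated by the entries of $\rho(g)-1$ for $g\in G^u$. Then
\[
p^5\,\mathfrak{d}_K\cdot b(t\alpha)=0 .
\]
\end{theo}

Note that $\alpha$ is not assumed to be an eigenvector. We use the method of Tate and Sen \cite{Ta,Sen80}, as in \cite{BC}. We give the details because the constants must be uniform.

\subsection*{Normalized traces}

By Proposition \ref{PropFil}, the compositum $L_0$ of $K$ and of the field cut out by $\rho\bmod p^8$ has depth at most $v+13$. Put
\[
m=v+15,\quad F=\Qp(\mu_{p^m}),\quad F_\infty=\Qp(\mu_{p^\infty}),\quad L=L_0F,\quad L_\infty=LF_\infty .
\]
Then $\dep(L)\leq v+14=m-1$. Since $\Qp(\mu_{p^{m+1}})$ has depth $m$, we get $L\cap F_\infty=F$. Let $\tau$ be a topological generator of $\Gal(L_\infty/L)$, and let $R:L_\infty\to L$ be the normalized trace.

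\begin{lem}\label{LemTrace}
The operator $\tau-1$ is bijective on $\ker R$. Put $S=(\tau-1)^{-1}(1-R)$. Then $pR$ and $p^2S$ preserve $\n{O}_{L_\infty}$.
\end{lem}

\begin{proof}
The valuation of the different of $L/F$ is
\[
\int_{-1}^\infty\big(|\Gal(F/\Qp)^u|^{-1}-|\Gal(L/\Qp)^u|^{-1}\big)\,du .
\]
The integrand vanishes for $u>m-2$. So the integral is at most $p^{1-m}+\sum_{i=1}^{m-2}p^{i-m}\leq1$. Using a dual basis for the trace form we obtain $p\n{O}_{L_\infty}\subset\n{O}_L\otimes_{\n{O}_F}\n{O}_{F_\infty}$.

Write $\n{O}_{F_\infty}=\n{O}_F\oplus\bigoplus_{i\geq1}Y_i$, where $Y_i$ is spanned over $\n{O}_F$ by the primitive $p^{m+i}$-th roots of unity. The map $R$ is the projection onto the first summand. The automorphism $\tau^{p^{i-1}}$ multiplies each of these roots by a primitive $p$-th root of unity. Hence $\tau-1$ is injective on $Y_i$, and its image contains $pY_i$. The lemma follows.
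\end{proof}

The operator $S'=p^2S$ is $\n{O}_L$-linear and satisfies $S'(\tau-1)^2=p^2(\tau-1)$. We will apply the next lemma to several modules built from $\n{O}_{L_\infty}$.

\begin{lem}\label{LemEigen}
Let $D$ be a $\Zp$-module with endomorphisms $\tau$, $S'$ and $Z$, such that $S'(\tau-1)^2=p^2(\tau-1)$ and $Z\tau=\tau Z$. Let $\beta\in D$ satisfy $(\tau-1)\beta=p^3Z\beta$. Assume that $D$ is $p$-adically separated, or that $\beta$ is torsion. Then $p^2(\tau-1)\beta=0$.
\end{lem}

\begin{proof}
The element $\beta'=p^2(\tau-1)\beta$ satisfies $\beta'=S'(\tau-1)^2\beta=pS'Z\beta'$. Hence $\beta'=p^i(S'Z)^i\beta'$ for all $i$.
\end{proof}

\subsection*{Descent}

\begin{lem}\label{LemP}
There is $P\in1+p^5\Mat_2(B\widehat{\otimes}\n{O}_C)$ with the following properties. The cocycle $U_g=P^{-1}\rho(g)\,{}^gP$ on $G_L$ is trivial on $G_{L_\infty}$. Its value $U=U_\tau$ lies in $1+p^6\Mat_2(B\otimes\n{O}_L)$, and $\det U=1$.
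\end{lem}

\begin{proof}
Put $H=G_{L_\infty}$. Let $U_h$ be a continuous cocycle on $H$ which is $\equiv1\bmod p^j$, with $j\geq8$. Choose an open normal subgroup $H'$ on which it is $\equiv1\bmod p^{j+2}$. By \cite[\S3.2]{Ta} there is $y\in C^{H'}$ with $\val(y)\geq-1$ and $\sum_{h\in H/H'}h(y)=1$. Put $Q=\sum h(y)U_h$, the sum being over representatives of $H/H'$. Then $Q\equiv1\bmod p^{j-1}$ and $Q^{-1}U_h\,{}^hQ\equiv1\bmod p^{j+1}$. Start from $\rho$, with $j=8$, and pass to the limit. We trivialize the cocycle on $H$ by a matrix which is $\equiv1\bmod p^7$.

The new cocycle has values in $(B\widehat{\otimes}\n{O}_C)^H$. This ring equals $B\widehat{\otimes}\n{O}_{L_\infty}$, since $B$ is topologically free over $\Zp$. Suppose that the value at $\tau$ is $1+X+E$, with $X\in p^6\Mat_2(B\otimes\n{O}_L)$ and $E\equiv0\bmod p^j$. This holds at the start with $X=0$ and $j=7$. Put
\[
X'=X+R(E),\qquad Y=E-R(E),\qquad Z=-S(E).
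\]
By Lemma \ref{LemTrace} these are divisible by $p^6$, $p^{j-1}$ and $p^{j-2}$ respectively, and ${}^\tau Z=Z-Y$. Therefore
\[
(1+Z)^{-1}(1+X+E)(1+{}^\tau Z)=1+X'+(1+Z)^{-1}(X'Z-ZX'-X'Y+YZ-Y^2),
\]
and the last term is divisible by $p^{j+4}$. Passing to the limit we obtain $P$ and $U$.

Finally, $\det P$ is fixed by $H$, and $(\tau-1)\det P=(\det U-1)\det P$. Lemma \ref{LemEigen} gives $\det U=1$.
\end{proof}

Fix a $\Zp$-basis $(y_i)$ of $\n{O}_L$. Let $J\subset B$ be the ideal generated by the coordinates, in this basis, of the entries of $U-1$. It plays the role of the vanishing ideal of the Sen operator.

\begin{prop}\label{PropKill}
We have $p^5\mathfrak{d}_K\cdot b(t\alpha)=0$ for all $t\in J$.
\end{prop}

\begin{proof}
Put $\widetilde{\alpha}=P^{-1}\alpha$ and $\widetilde{b}=b\circ P$. For $g\in G_L$ and $w\in W\otimes\n{O}_C$ we have
\[
{}^g\widetilde{\alpha}=U_g^{-1}\widetilde{\alpha},\qquad g(\widetilde{b}(w))=\widetilde{b}(U_g\,{}^gw).
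\]
By Tate's result used above, $p\cdot(\n{O}_C/p^k)^H\subset\n{O}_{L_\infty}/p^k$ for all $k$. Hence $p\widetilde{\alpha}$ belongs to $W\otimes\n{O}_{L_\infty}$. Likewise, $p\widetilde{b}$ restricts to an element of the $p$-adically separated module $\Hom_{\n{O}_L}(W\otimes\n{O}_L,L_\infty/\n{O}_{L_\infty})$. We apply Lemma \ref{LemEigen} to these two elements. For the first, $Z$ is multiplication by $p^{-3}(U^{-1}-1)$. For the second, $Z$ is precomposition with $p^{-3}(U-1)$. We get
\begin{equation}\label{eqBoth}
p^3(U-1)\widetilde{\alpha}=0,\qquad p^3\,\widetilde{b}\circ(U-1)=0 .
\end{equation}

Now we use that the rank is two. Let $X\mapsto X^*=\Tr(X)-X$ be the adjugate. As $\det U=1$, we have $(U-1)^*=-(U-1)U^{-1}$. So for every $X\in\Mat_2(B)$,
\[
\Tr(X(U-1))=X(U-1)-(U-1)U^{-1}X^* .
\]
Call this scalar $\theta$, and write $\theta=\sum\theta_i\otimes y_i$. By (\ref{eqBoth}) we have $p^3b(\theta\alpha)=p^3\widetilde{b}(\theta\widetilde{\alpha})=0$. As $X$ varies, the $\theta_i$ generate $J$ as a group.

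The element $b(\theta_i\alpha)$ is fixed by $G_K$. By Ax's theorem, $z_i=p^2b(\theta_i\alpha)$ lies in $K/\n{O}_K$. The argument above applies to each conjugate pair $(\sigma\alpha,\sigma b\sigma^{-1})$ with $\sigma\in G$, and gives $\sum_iy_i\,p^3\sigma(z_i)=0$. Let $c\in\n{O}_K$. Multiplying by $\sigma(c)$ and summing over $\Gal(K/\Qp)$, we get
\[
\sum_iy_i\,p^3\Tr_{K/\Qp}(cz_i)=0 .
\]
The map $\n{O}_L\otimes\Qp/\Zp\to C/\n{O}_C$ is injective. So $p^3\Tr_{K/\Qp}(cz_i)=0$ for all $c$ and $i$, which means that $p^3\mathfrak{d}_Kz_i=0$.
\end{proof}

\begin{prop}\label{PropSenDepth}
For every $k$, the reduction of $\rho$ to $A=B/(J,p^k)$ has depth at most $v+21$.
\end{prop}

\begin{proof}
Let $V=A^2$. The group $G_L$ acts through $1+p^8\Mat_2(A)$, hence trivially on $V[p^3]$. So we may apply Proposition \ref{PropFil} with $\delta_j=\max(v+14,\dep(p^jV))$.

Let $L'$ be the compositum of $L$ and of the field cut out by $p^5V$; its depth is at most $\delta_5$. For $g\in G_{L'}$, the matrix $\phi(g)=\rho(g)-1$ is divisible by $p^8$ and killed by $p^5$. So $\phi$ is a homomorphism. Over $A$ we have $U=1$, that is $\rho(g)\,{}^gP=P$. Since $P\equiv1\bmod p^5$,
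\[
P-{}^gP=\phi(g)\,{}^gP=\phi(g).
\]
It follows that for every linear form $\mu:\Mat_2(A)\to\Qp/\Zp$, the character $\mu\circ\phi$ is a coboundary in $C/\n{O}_C$. Lemma \ref{LemChar}(3) gives $\delta_0\leq\delta_5+4$. By Proposition \ref{PropFil}(2), $\delta_0\leq v+21$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoSen}]
Choose $k$ with $p^k\alpha=0$. By Proposition \ref{PropSenDepth} we have $t\in J+p^kB$. Now apply Proposition \ref{PropKill}.
\end{proof}

\section{Cohomology classes attached to torsion forms}\label{SecClasses}

In this section $n\geq12$, $r\in\frac{1}{Np^n}\bb{Z}_{>0}$ and $\gamma=\left(\begin{smallmatrix}1&p^n\\0&1\end{smallmatrix}\right)$.

\subsection*{The \v{C}ech complex}

For $\n{Y}\in\{\n{U},\n{V},\n{Z}\}$ put $\n{Q}(\n{Y})=\s{O}(\n{Y})/\s{O}^+(\n{Y})$. Let $\check{\n{H}}$ be the cokernel of
\begin{equation}\label{eqCech}
\n{Q}(\n{U})\oplus\n{Q}(\n{V})\longrightarrow\n{Q}(\n{Z}).
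\end{equation}
By almost acyclicity and the primitive comparison theorem \cite[Theo.~5.1]{Sch13}, the natural maps
\[
\check{\n{H}}\longrightarrow\HH^1_{et}(\n{X},\s{O}/\s{O}^+)\longleftarrow\n{H}\otimes\n{O}_C
\]
are almost isomorphisms, see \cite[\S IV.2]{Sch15} and \cite[Prop.~4.4]{RC}. Similarly, the kernel of (\ref{eqCech}) consists almost of locally constant functions. An almost isomorphism has a canonical inverse up to $p$, which sends $z$ to $p^{1/2}$ times any preimage of $p^{1/2}z$. We obtain $\n{O}_C$-linear maps
\[
\iota:\n{H}\otimes\n{O}_C\to\check{\n{H}},\qquad\iota':\check{\n{H}}\to\n{H}\otimes\n{O}_C,\qquad\iota\iota'=p^2,
\]
which commute with $\bb{T}$, $\Gamma_n$ and $G$.

Let $f\in\HH^0(X_n,\omega^j\otimes\Qp/\Zp)$, and let $\kappa$ be a section of $p(\omega^+)^{-j}$ over $\n{Y}$. The product $f\kappa$ is $p$ times a section of $\s{O}/\s{O}^+$, so it belongs to $\n{Q}(\n{Y})$. If $\kappa$ is Hecke invariant, then $t(f\kappa)=(tf)\kappa$ for all $t\in\bb{T}$.

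\subsection*{Fourier coefficients of a class}

The residue disc of the standard cusp lies in $\n{U}$, since $x=0$ on it. The coefficient of $q^r$ therefore extends by continuity from finite level to a map $a_r:\n{Q}(\n{U})\to C/\n{O}_C$. The group $\gamma^{\Zp}$ acts on $q$-expansions by multiplying each monomial by a root of unity, and it fixes $q^r$. So $a_r\circ g=a_r$ for $g\in\gamma^{\Zp}$.

Put $y=-\xi_2/\xi_1$, and let
\[
\n{A}=\xi_1^{-1}\,\Zp\langle y/p^n\rangle .
\]
This is a lattice in the space of analytic functions of $\xi\in\varepsilon_1+p^n\Zp^2$ which are homogeneous of degree $-1$. The group $\Gamma_n$ acts by $(gh)(\xi)=h(g^{-1}\xi)$, and $\Gamma_{n+k}$ acts trivially on $\n{A}/p^k$. Let $\Lambda$ be either $\n{A}$ or the module $\Zp$ of constant functions. In both cases, evaluation at $\varepsilon_1$ is invariant under $\gamma^{\Zp}$.

Let $h\in(\check{\n{H}}\otimes\Lambda)^{\Gamma_n}$ be the class of $c\in\n{Q}(\n{Z})\otimes\Lambda$. For $g\in\gamma^{\Zp}$ we can write $(g-1)c=c_{\n{U}}(g)+c_{\n{V}}(g)$, with the two terms defined over $\n{U}$ and $\n{V}$ respectively. We set
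\[
b_r(h)=a_r\big(c_{\n{U}}(\gamma)(\varepsilon_1)\big)\in C/\n{O}_C .
\]

\begin{lem}\label{Lemb}
The map $b_r$ is well defined and $\n{O}_C$-linear. If $\Lambda=\n{A}$, it is $G_{K_n}$-equivariant.
\end{lem}

\begin{proof}
Two decompositions differ by an element of the kernel of (\ref{eqCech}), tensored with $\Lambda$. The map $a_r$ vanishes on this kernel, because $r>0$ and $C/\n{O}_C$ has no non-trivial almost zero element. Changing $c$ changes $c_{\n{U}}(g)$ by an element of the image of $g-1$, which does not affect the value either. For the same reasons, $g\mapsto a_r(c_{\n{U}}(g)(\varepsilon_1))$ is a locally constant homomorphism on $\gamma^{\Zp}$.

Let $\sigma\in G_{K_n}$, let $\chi\in1+p^n\Zp$ be its cyclotomic character, and put $d=\mathrm{diag}(\chi,1)\in\Gamma_n$. The action of $\sigma$ on the basis of the Tate curve shows that $a_r\circ d\sigma=\sigma\circ a_r$. The class $\sigma h=d\sigma h$ is represented by $d\sigma c$. Since $d^{-1}\gamma d=\gamma^{1/\chi}$, the $\n{U}$-component of $(\gamma-1)d\sigma c$ is $d\sigma\,c_{\n{U}}(\gamma^{1/\chi})$. Therefore
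\[
b_r(\sigma h)=\sigma\,a_r\big(c_{\n{U}}(\gamma^{1/\chi})(\chi^{-1}\varepsilon_1)\big)=\chi^{-1}\chi\cdot\sigma b_r(h).
\]
The factor $\chi^{-1}$ comes from the exponent of $\gamma$, and the factor $\chi$ from homogeneity of degree $-1$.
\end{proof}

\subsection*{Weight two}

We first relate the Hecke action on torsion forms to \'etale cohomology. The point is that the loss does not depend on $n$.

\begin{prop}\label{PropTwo}
Let $1\leq k\leq n-11$. If $t\in\bb{T}$ annihilates $\n{H}_\m^{\Gamma_n}[p^{k+11}]$, then it annihilates $\n{M}_{n,\m}[p^k]$.
\end{prop}

\begin{proof}
Multiplication by $(e_1,e_2)$ is a Hecke equivariant map from $\n{M}_n[p^k]$ to $\HH^0(X_n,\omega^2/p^k)^2$. It is injective by the $q$-expansion principle. The group $\HH^0(X_n,\omega^2\otimes\Qp/\Zp)_\m$ is divisible by Proposition \ref{PropVan}. So it suffices to prove that $p^{11}tf=0$ for every $f$ in this group with $p^{k+11}f=0$.

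By Proposition \ref{PropVan} there is $s\in\HH^0(X_n,\omega^2)$ with $s\equiv e_1e_2\bmod p^n$. The group $\Gamma_n$ acts on $\pi_0(\n{X})\cong(\bb{Z}/N)^\times\times\Zp^\times$ through the determinant. Hence there is a continuous function $\nu:\pi_0(\n{X})\to1+p^n\Zp$ with $g\nu=\det(g)\nu$. Over $\n{Z}$ put
\[
\kappa=p^{9-n}\Big(\frac{\nu}{e_1e_2}-\frac1s\Big).
\]
This is a section of $p(\omega^+)^{-2}$, because $|e_1e_2|=|s|\geq|p|^4$ on $\n{Z}$.

The expression $D(\xi,\xi')=\det(\xi,\xi')/(e(\xi)e(\xi'))$ satisfies $D(\xi,\xi'')=D(\xi,\xi')+D(\xi',\xi'')$. For $g\in\Gamma_n$ we get
\[
(g-1)\kappa=p^{9-n}\nu\,\big(D(\varepsilon_2,g\varepsilon_2)+D(g\varepsilon_1,\varepsilon_1)\big).
\]
The two terms extend to sections of $p(\omega^+)^{-2}$ over $\n{U}$ and $\n{V}$ respectively. So the class $[f\kappa]\in\check{\n{H}}$ is fixed by $\Gamma_n$. After multiplying by $f$ we may replace $\nu$ by $1$ in this formula, and then both terms are Hecke invariant. The $q$-expansion of $D(\varepsilon_2,\gamma\varepsilon_2)$ is $-p^n$. Therefore
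\[
b_r\big(\iota(t'\iota'[f\kappa])\big)=-p^{11}a_r(t'f)\qquad\text{for all }t'\in\bb{T}.
\]

Choose $t_0\in\bb{T}$ which acts on $f$ and on $\iota'[f\kappa]$ as the projection to the $\m$-part. Then $t_0\iota'[f\kappa]$ lies in $\n{H}_\m^{\Gamma_n}[p^{k+11}]\otimes\n{O}_C$. Taking $t'=tt_0$ we get $p^{11}a_r(tf)=0$ for all $r>0$. The same holds for the translates of $f$, and $f$ is cuspidal. Hence $p^{11}tf=0$.
\end{proof}

Since $\n{M}_n\subset\n{M}_{n+1}$, the proposition shows that the action of $\bb{T}$ on $\n{M}_{n,\m}$ extends continuously to $T$, for every $n\geq0$.

\subsection*{Weight one}

Put $W=(\n{H}_\m\otimes\n{A})^{\Gamma_n}$. By Lemma \ref{Lemb}, $b_r\circ\iota$ is a $G_{K_n}$-equivariant map $W\otimes\n{O}_C\to C/\n{O}_C$.

\begin{prop}\label{PropOne}
Let $f\in\n{M}_{n,\m}$. There is $\alpha\in W\otimes\n{O}_C$, fixed by $G_{K_n}$, such that
\[
b_r(\iota(t\alpha))=2p^9a_r(tf)\qquad\text{for all }t\in T\text{ and }r>0 .
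\]
\end{prop}

\begin{proof}
By Proposition \ref{PropVan} there is $s\in\HH^0(X_n,\omega^2)$ with $s\equiv e_2^2\bmod p^n$. On $\n{U}$ we have $|e_2|\geq|p|^2$, so $\log(e_2^2/s)$ is defined and lies in $p^{n-4}\s{O}^+(\n{U})$. On $\n{V}$, the function
\[
\xi\longmapsto\frac{1}{e(\xi)}=\frac{1}{\xi_1e_1(1-y/x)}
\]
is a $\Gamma_n$-invariant section of $p^{-2}(\omega^+)^{-1}\widehat{\otimes}\n{A}$. Hence
\[
\kappa=p^{7-n}\,\frac{\log(e_2^2/s)}{e(\xi)}
\]
is a section of $p(\omega^+)^{-1}\widehat{\otimes}\n{A}$ over $\n{Z}$. It is fixed by $G_{K_n}$.

Let $g\in\Gamma_n$ have second column $(w_1,w_2)$, and put $\lambda_g(X)=\log(w_1X+w_2)\in p^n\Zp\langle X\rangle$. We have $ge_2=(w_1x+w_2)e_2$ and $e(\xi)=\xi_1e_2(x-y)$. Thus
\begin{equation}\label{eqKey}
(g-1)\kappa=2p^{7-n}\,\frac{\lambda_g(x)-\lambda_g(y)}{\xi_1e_2\,(x-y)}+2p^{7-n}\,\frac{\lambda_g(y)}{e(\xi)} .
\end{equation}
The difference quotient of $\lambda_g$ lies in $p^n\Zp\langle x,y\rangle$. So the first term extends to a section of $p(\omega^+)^{-1}\widehat{\otimes}\n{A}$ over $\n{U}$, and the second extends to such a section over $\n{V}$. As $f$ is defined on the whole curve, the class $[f\kappa]\in\check{\n{H}}\otimes\n{A}$ is fixed by $\Gamma_n$. It is also fixed by $G_{K_n}$.

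The section $\kappa$ need not be Hecke invariant, but both terms of (\ref{eqKey}) are, since $s$ has disappeared from them. Hence, for $t'\in\bb{T}$, the element $(\gamma-1)t'(f\kappa)$ is the product of $t'f$ and of the right hand side of (\ref{eqKey}) for $g=\gamma$. At $\xi=\varepsilon_1$ the first term is $2p^{7-n}\log(1+p^nx)/(e_2x)$, and its $q$-expansion is $2p^7$. Therefore
\[
b_r\big(\iota(t'\iota'[f\kappa])\big)=2p^9a_r(t'f).
\]

Let $\alpha$ be the $\m$-part of $\iota'[f\kappa]$. The ring $\bb{T}$ acts on $f$ and on $\iota'[f\kappa]$ through a finite quotient. Given $t\in T$, we can thus choose $t'\in\bb{T}$ with $t'f=tf$ and $t'\iota'[f\kappa]=t\alpha$. The proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{SecProofs}

\subsection*{The ramification bound}

\begin{proof}[Proof of Theorem \ref{TheoA}]
Suppose first that $n\geq12$. We check the hypotheses of Section \ref{SecSen} for $W=(\n{H}_\m\otimes\n{A})^{\Gamma_n}$, with $K=K_n$ and $v=n+4$.

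By (\ref{eqHS}), $W$ is a divisible torsion group. So $\End(W)$ is $p$-torsion free and $p$-adically complete, and an endomorphism is divisible by $p^k$ if and only if it kills $W[p^k]$. Let $B\subset\End(W)$ be the $p$-adic closure of the ring of endomorphisms of the form $t/p^k$, with $t\in T$ and $k\geq0$. It is commutative, $p$-torsion free and $p$-adically complete, and $W$ is a $\Mat_2(B)$-module.

Since $\Gamma_{n+k}$ acts trivially on $\n{A}/p^k$, we have
\[
W[p^k]\subset\n{H}_\m^{\Gamma_{n+k}}[p^k]\otimes\n{A}.
\]
So $T\to B$ is continuous for the $p$-adic topology of $B$. For $k=1$, Proposition \ref{PropJac} shows that $I_u$ maps into $pB$ for $u>n+4$. Thus $\rho\bmod pB$ has depth at most $n+4$.

Let $\ell\equiv1\bmod Np^n$ be a prime. On $\n{H}$, the operator $s_\ell$ is the action of the scalar $\ell\in\Gamma_n$. This scalar acts on $\n{A}$ as multiplication by $\ell$, so $\ell s_\ell=1$ on $W$. By (\ref{eqES}) and Chebotarev's theorem, $\det\rho$ is trivial on $G_{K_n}$ over $B$.

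We apply Theorem \ref{TheoSen} to the class of Proposition \ref{PropOne} and to $b=b_r\circ\iota$. As $p^n\in\mathfrak{d}_{K_n}$, we get $p^{n+15}a_r(tf)=0$ for all $f\in\n{M}_{n,\m}$, all $r>0$ and all $t\in I_u$ with $u>n+25$. By cuspidality and the $q$-expansion principle,
\begin{equation}\label{eqAlmost}
p^{n+15}I_u\cdot\n{M}_{n,\m}=0\qquad\text{for }u>n+25 .
\end{equation}

It remains to remove the power of $p$. By Propositions \ref{PropJac} and \ref{PropFil}, $\n{H}_\m^{\Gamma_n}[p^{12}]$ has depth at most $n+20$. By Proposition \ref{PropTwo}, $I_u$ then annihilates $\n{M}_{n,\m}[p]$ for $u>n+20$. Fix $k$, and let $G$ act through $\rho$ on $V=(p^j\n{M}_{n,\m}[p^k])^2$. Then $\dep(V[p^3])\leq n+24$, and $\dep(p^{n+15-j}V)\leq n+25$ by (\ref{eqAlmost}). Proposition \ref{PropFil}(1) gives
\[
\dep(V)\leq(n+25)+(n+15-j)+1=2n-j+41 .
\]
Since $k$ is arbitrary, this proves the theorem for $n\geq12$, with $41$ in place of $65$. For $n<12$ we have $\n{M}_n\subset\n{M}_{12}$, so $I_u$ annihilates $\n{M}_{n,\m}$ for $u>65$.
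\end{proof}

\begin{proof}[Proof of Corollary \ref{CorA}]
The $\n{O}_n$-module $A$ is a sum of finite cyclic modules. So $\HH^0(X_n,\omega\otimes_{\n{O}_n}A)$ embeds Hecke equivariantly in a sum of copies of $\n{M}_n$. Since $f$ has zero annihilator in $A$, its eigenvalues factor through the image of $T$ in $\End(\n{M}_{n,\m})$. The first assertion follows from Theorem \ref{TheoA}. In the situation of the second, $r$ has depth at most $2n+65$. By Sen's theorem \cite{Sen72}, a $p$-adic Lie extension of finite depth has finite inertia group.
\end{proof}

\begin{remark}\label{RemSharp}
Suppose that $\m$ comes from a classical eigenform of weight one. Twist it by a Dirichlet character of conductor $p^n$ and $p$-power order. For $n$ large, we obtain a form of level $\Gamma(Np^n)$ which belongs to $\m$ and whose Galois representation has depth $n-1$. So for $u<n-1$, no power of $p$ annihilates $I_u\n{M}_{n,\m}$.
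\end{remark}

\subsection*{Faithfulness at infinite level}

\begin{proof}[Proof of Theorem \ref{TheoB}]
Let $\widehat{\bb{T}}$ be the completion of $\bb{T}$ with respect to its actions on the finite groups $\HH^1_{et}(X(Np^n)_{\overline{\bb{Q}}},\bb{Z}/p^k)$ and $\HH^0(X_n,\omega^j/p^k)$, for $j=1,2,3$. This profinite ring acts on $\HH^0(\n{X},\omega^j)$ by Proposition \ref{PropVan}. It also acts on $\HH^1(\n{X},\s{O})=\widetilde{\HH}^1\widehat{\otimes}C$. Here $\widetilde{\HH}^1=\varprojlim_k\n{H}[p^k]$ is the completed cohomology, which is torsion free \cite[Prop.~4.4]{RC}. Continuous $\bb{T}$-linear maps between these spaces are $\widehat{\bb{T}}$-linear.

Suppose that an element of $T$ annihilates every $\n{M}_{n,\m}$. Lift it to an element $t$ of the direct factor $\widehat{\bb{T}}_\m$ of $\widehat{\bb{T}}$. Then $t$ annihilates every $\n{M}_n$, hence also $\HH^0(\n{X},\omega)$.

Let $f\in\HH^0(X_n,\omega^3)$ with $n\geq12$, and let $\gamma$ be as in Section \ref{SecClasses}. Since $\HH^1(\n{X},\omega)=0$, we can write $f/(e_1e_2)=h_{\n{U}}+h_{\n{V}}$ on $\n{Z}$, with $h_{\n{U}}\in\omega(\n{U})$ and $h_{\n{V}}\in\omega(\n{V})$. Apply $\gamma-1$ to this identity. We find that the sections
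\[
(\gamma-1)h_{\n{U}}+\frac{p^nf}{e_2(e_2+p^ne_1)}\quad\text{on }\n{U},\qquad-(\gamma-1)h_{\n{V}}\quad\text{on }\n{V}
\]
glue to an element $h\in\HH^0(\n{X},\omega)$. For $r\in\frac{1}{Np^n}\bb{Z}_{\geq0}$, the coefficient $a_r$ vanishes on the image of $\gamma-1$. Hence $a_r(t'h)=p^na_r(t'f)$ for all $t'\in\bb{T}$, and by continuity for $t'=t$. So $a_r(tf)=0$. The same holds for the translates of $f$, whence $tf=0$.

Since $\HH^1(X_n,\omega^3)=0$, the classical forms span a dense subspace of $\HH^0(\n{X},\omega^3)$. So $t$ annihilates this space. It then annihilates $\HH^0(\n{X},\omega^2)$, which embeds in $\HH^0(\n{X},\omega^3)^2$ via $(e_1,e_2)$. The Koszul complex of $(e_1,e_2)$ is an exact sequence
\[
0\to\s{O}\to\omega^{\oplus2}\to\omega^2\to0 .
\]
As observed in \cite[Rem.~4.2]{RC}, it gives a surjection $\HH^0(\n{X},\omega^2)\to\HH^1(\n{X},\s{O})$. This map is continuous and Hecke equivariant. Therefore $t$ annihilates $\widetilde{\HH}^1$, hence each $\n{H}[p^k]=\widetilde{\HH}^1/p^k$, and its image in $T$ is zero.

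Finally, the annihilators of the $\n{M}_{n,\m}$ form a decreasing sequence of closed ideals of the compact ring $T$, with zero intersection. So every open ideal contains one of them.
\end{proof}

\end{document}
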